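\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\Rad}{Rad}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1.}}

\newtheorem*{maintheorem}{Main Theorem}
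\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Factorial covers of $\QQ$-factorial varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Divisor class group, factorial ring, finite quotient, class field
tower, Noether--Lefschetz theorem}
\subjclass[2020]{14C22, 13C20, 13F15, 14E20}

\begin{document}

\begin{abstract}
Let $X$ be a normal variety over an algebraically closed field of
characteristic $0$. We prove that $X$ is $\QQ$-factorial if and only if it is
the quotient of a locally factorial variety by a finite abelian group. If $X$
is affine, then its class group is torsion if and only if its coordinate ring
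is the ring of invariants of a finite group acting on a finitely generated
factorial domain. We also show that the embedding problem behind the class
field tower, which has a negative answer for rings of integers, has a positive
answer for finitely generated rings of characteristic $0$ and dimension at
least three.
\end{abstract}

\maketitle

\section{Introduction}

If a normal Noetherian domain $R$ has a finite extension with unique
factorisation, then taking norms shows that its class group $\Cl(R)$ is
torsion. The \emph{embedding problem} asks for the converse. For rings of
integers it is equivalent to Philipp Furtw\"angler's class field tower problem,
which Evgeny Golod and Igor Shafarevich answered negatively in \cite{Golod}.
The problem has a local version as well: is every $\QQ$-factorial variety
finitely covered by a locally factorial one, or even a quotient of such a
variety by a finite group?

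We solve both versions for varieties in characteristic $0$, and the first one
for arithmetic schemes of dimension at least three. In all these cases the
answer is positive. More precise statements are Theorems~\ref{thm:local},
\ref{thm:affine} and~\ref{thm:arith}.

\begin{maintheorem}
Let $k$ be an algebraically closed field of characteristic $0$.
\begin{enumerate}
\item A normal variety $X$ over $k$ is $\QQ$-factorial if and only if
$X=Y/G$ for a locally factorial variety $Y$ and a finite abelian group $G$.
One can arrange that the pullback $\Cl(X)\to\Cl(Y)$ is bijective.
\item A normal domain $R$ of finite type over $k$ has torsion class group if
and only if $R=S^G$ for a factorial domain $S$ of finite type over $k$ and a
finite group $G$.
\item A normal domain $R\supset\ZZ$ of finite type over $\ZZ$ with
$\dim R\geq3$ has torsion class group if and only if it is contained in a
factorial domain which is finite as an $R$-module.
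\end{enumerate}
\end{maintheorem}

In (1) we assume neither quasi-projectivity nor any further condition on the
singularities. By (3), the ring $\OO_K[x,y]$ has a factorial finite extension
for every number field $K$, even when $\OO_K$ has none. Our method does not
decide the remaining arithmetic case $\dim R=2$.

A small example shows why the usual index one cover does not work, and what we
use in its place.

\begin{example}\label{ex:quadric}
Let $Q\subset\Aff^4$ be the cone $x_1^2+x_2^2+x_3^2+x_4^2=0$ with the
involution $\iota(x)=(-x_1,-x_2,-x_3,x_4)$, and let $X=Q/\iota$. The involution
is free outside the origin and exchanges the two families of planes on $Q$. So
it acts by $-1$ on $\Cl(Q)=\ZZ$, and $\Cl(X)=\ZZ/2$. The non-trivial class dies
on $Q$, but a class of infinite order appears there. Therefore no finite cover
of $Q$ is even $\QQ$-factorial.

Let $\iota$ act on $\Gm=\Spec k[t^{\pm1}]$ by $t\mapsto-t$. Over the smooth
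locus of $X$, the fourfold $W=(Q\times\Gm)/\iota$ is the $\Gm$-torsor of the
non-trivial class, so $\Cl(W)=0$. Let $a$ be a general linear combination of
$1$ and of generators of $k[X]$, and put
\[
Y=\{t^2+t^{-2}=a\}\subset W.
\]
Then $Y$ is finite over $X$, and a Lefschetz theorem gives $\Cl(Y)=0$. The
substitutions $t\mapsto-t$ and $t\mapsto t^{-1}$ generate a group
$G=(\ZZ/2)^2$ with $Y/G=X$. Note that $Y$ has two ordinary double points, at
which the completed local rings are not factorial.
\end{example}

The general proof follows this pattern. We first make the divisors principal,
or Cartier, on a finite cover $W$ of a vector bundle over $X$ whose class group
is easy to compute. Then we pull $W$ back along a section of the bundle. To
obtain a Galois cover, we have to use a section rather than a multisection, so
the linear system on $W$ has very little positivity in the fibre direction.
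This matters when $X$ is a surface, and we prove a Noether--Lefschetz theorem
for that situation.

Domains with torsion class group were studied by Uwe Storch in \cite{Storch}
under the name \emph{almost factorial}. That torus torsors kill class groups is
familiar from the theory of Cox rings, see for example \cite{EKW}. Using such
torsors, Lukas Braun and Joaqu\'in Moraga show in \cite{Braun-Moraga} that
every variety of klt type is a quotient of a variety with canonical factorial
singularities. Their group is reductive and in general of positive dimension.
For $\QQ$-factorial quasi-projective varieties, Corollary~\ref{cor:klt} gives a
finite abelian group.

The closest result to (1) is due to Anton Geraschenko and Matthew Satriano
\cite{Geraschenko-Satriano}, who study William Fulton's question whether a
variety with quotient singularities is a finite quotient of a smooth one. They
prove this for quasi-projective quotients of smooth varieties by tori acting
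with finite stabilisers. Their covers, like those of Yujiro Kawamata
\cite{Kawamata}, come from roots of general divisors, and we use the same
covers for (1). What we add is that they can be chosen not to enlarge the class
group. Cutting a finite cover out of a fibration by general hypersurfaces is a
device of Andrew Kresch and Angelo Vistoli \cite{Kresch-Vistoli}.

For $\dim X\geq3$ the Lefschetz theorem we need is that of G.~V.~Ravindra and
Vasudevan Srinivas \cite{RS06}. Noether--Lefschetz theorems for class groups
were proved by the same authors \cite{RS09} and by Lena Ji \cite{Ji}, under
positivity assumptions which we do not have. Double covers of smooth surfaces
were treated by Alexandru Buium \cite{Buium}. As in \cite{Ji}, we reach
countable fields through a specialisation theorem of Yves Andr\'e \cite{Andre}.

\medskip
Section~\ref{sec:prelim} collects what we need on class groups and hyperplane
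sections. In Section~\ref{sec:covers} we prove the Lefschetz theorem for
sections, Proposition~\ref{prop:lefschetz}, and deduce parts (1) and (2).
Section~\ref{sec:arith} applies it to rings of finite type over $\ZZ$, where in
addition the fibres over all primes have to be controlled.

\subsubsection*{Notations and Conventions}
Throughout, $k$ is algebraically closed of characteristic $0$. Varieties are
integral and separated, and divisors are Weil divisors. An open subset is
\emph{big} if its complement has codimension at least two. A \emph{cover} is a
finite surjective morphism of normal varieties. Resolutions are projective. We
use the Bertini theorems on smoothness, normality and integrality without
further mention; for integrality see \cite{Jouanolou}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Class groups}

The class group of a normal variety $X$ is the Picard group of any smooth big
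open subset. This defines the pullback along a cover, and the restriction to a
normal subvariety which meets $X_\reg$ in a big open subset. Over a smooth
base, passing to the total space of a vector bundle does not change the class
group. Passing to the $\Gm^r$-torsor of line bundles $L_1,\dots,L_r$ divides it
by the subgroup generated by the $L_i$.

For a cover $\pi\colon Y\to X$ we have $\pi_*\pi^*=\deg\pi$, and $\pi_*$ sends
Cartier divisors to Cartier divisors. So if $Y$ is $\QQ$-factorial, or has
torsion class group, then the same holds for $X$. If $\pi$ is Galois with group
$G$, then $\Cl(X)_\QQ=\Cl(Y)_\QQ^G$.

\begin{lemma}\label{lem:finite}
Let $X$ be a normal variety. If $X$ is $\QQ$-factorial, then $\Cl(X)/\Pic(X)$
is finite. If $\Cl(X)$ is torsion, then it is finite.
\end{lemma}

\begin{proof}
Choose a resolution $\sigma\colon\wt X\to X$ with $\wt X$ open in a smooth
projective variety $Z$, and let $A=\Pic^0(Z)$. The map $\Pic(Z)\to\Cl(X)$ is
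surjective with finitely generated kernel, and $\NS(Z)$ is finitely generated.
Recall from \cite{Frey-Jarden} that the $k$-points of a non-zero abelian
variety form a group of infinite rank. So if $\Cl(X)$ is torsion, then $A=0$,
and the second claim follows.

For the first claim it suffices to show that the image $D$ of any $L\in A(k)$
is Cartier. Fix a closed point $x\in X$ and let
$F_j=\wt X\times_X\Spec\OO_{X,x}/\mathfrak m_x^j$. If $rD$ is Cartier, then
$L^r\otimes\sigma^*\OO(-rD)$ is given by an exceptional divisor which is
numerically trivial over $X$. This divisor vanishes by the negativity lemma
\cite[Lem.~3.39]{Kollar-Mori}. Hence all $k$-points in the image of
$A\to\Pic_{F_j/k}$ are torsion, and so this image is zero.

Thus $L$ is trivial on every $F_j$. The images of $H^0(F_j,L)$ in the
finite-dimensional space $H^0(F_1,L)$ stabilise, and each contains a nowhere
vanishing section. By the theorem on formal functions, such a section extends
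to the preimage of a neighbourhood of $x$. After shrinking the neighbourhood it
trivialises $L$, so $D$ is Cartier at $x$.
\end{proof}

\begin{lemma}\label{lem:chow}
Every point of a normal variety $X$ has a big quasi-projective open
neighbourhood.
\end{lemma}

\begin{proof}
Let $U$ be an affine neighbourhood. By Chow's lemma in the form of
\cite[Cor.~5.7.14]{Raynaud-Gruson}, there is a projective birational morphism
$X'\to X$ with $X'$ quasi-projective which is an isomorphism over $U$. As $X$
is normal, the largest open set over which it is an isomorphism is big.
\end{proof}

\subsection*{Hyperplane sections}

Let $Z$ be a normal projective variety of dimension at least three and
$f\colon Z\to\PP$ a finite morphism to a projective space. By a
\emph{hyperplane section} of $Z$ we mean the preimage of a hyperplane. If
$\wt Z\to Z$ is a resolution, then the pullback $H$ of the hyperplane class is
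nef and big on $\wt Z$. The preimage $\wt Y$ of a general hyperplane section
$Y$ is a resolution of $Y$. Kawamata--Viehweg vanishing gives
\begin{equation}\label{eq:KV}
H^i(\wt Z,\OO)\cong H^i(\wt Y,\OO)\qquad\text{for }i<\dim Y.
\end{equation}
In particular $\Pic^0(\wt Z)\to\Pic^0(\wt Y)$ is surjective.

\begin{theorem}[{\cite[Thm.~1]{RS06}}]\label{thm:RS}
For a general hyperplane section $Y$, the restriction $\Cl(Z)\to\Cl(Y)$ is
bijective if $\dim Z\geq4$, and injective if $\dim Z=3$.
\end{theorem}

The next two lemmas deal with the cokernel for threefolds.

\begin{lemma}\label{lem:torsionfree}
Let $k=\CC$ and $\dim Z=3$. For general $Y$, the cokernel of
$\Cl(Z)\to\Cl(Y)$ is torsion-free.
\end{lemma}

\begin{proof}
Put $U=Z_\reg$ and $U'=Y\cap U$, so that $\Cl(Z)=\Pic(U)$ and
$\Cl(Y)=\Pic(U')$. The pair $(U,U')$ is $2$-connected by the Lefschetz theorem
for quasi-finite maps from smooth varieties
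\cite[Part~II, \S1.2]{Goresky-MacPherson}. So for every $r\geq1$, restriction
is bijective on $H^1(-,\mu_r)$ and injective on $H^2(-,\mu_r)$. By the Kummer
sequence, $\Pic(U)\to\Pic(U')$ is surjective on $r$-torsion and injective
modulo $r$.

Suppose that $rL=E|_{U'}$ with $L\in\Pic(U')$ and $E\in\Pic(U)$. Then $E=rE'$
for some $E'$. The class $L-E'|_{U'}$ is $r$-torsion, so it comes from $U$, and
therefore $L$ does.
\end{proof}

\begin{lemma}\label{lem:NL}
Let $k=\CC$ and $\dim Z=3$. Suppose that the function field of $Z$ is Galois
over that of $f(Z)$, with group $\Pi$. Let $G\subset\Pi$ be a normal subgroup
and $\wt Z$ a $\Pi$-equivariant resolution such that
\begin{enumerate}
\item[(i)] $G$ acts trivially on $H^2(\wt Z,\OO)$;
\item[(ii)] every irreducible representation of $\Pi$ which is non-trivial on
$G$ occurs in $H^0(\wt Z,K_{\wt Z}+H)$.
\end{enumerate}
Then for very general $Y$, the space $\Cl(Y)_\QQ$ is spanned by $\Cl(Y)_\QQ^G$
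and the image of $\Cl(Z)_\QQ$.
\end{lemma}

\begin{proof}
Over a dense open subset of the dual space $\PP^\vee$, the groups
$H^2(\wt Y,\CC)$ form a semisimple local system with an action of $\Pi$. It is
the direct sum of the span of the curves contracted by $\wt Y\to Y$ and of the
orthogonal complement of this span. The complement is the intersection
cohomology $\IH^2(Y)$. The total space of the family of all $\wt Y$ is a
projective bundle over $\wt Z$. So by the global invariant cycle theorem, the
monodromy invariants in $H^2(\wt Y)$ are the image of $H^2(\wt Z)$.

Write $\IH^2(Y)=\bigoplus_\rho\rho\otimes M_\rho$, where $\rho$ runs through
the irreducible representations of $\Pi$. We claim that each local system
$M_\rho$ has at most one non-constant irreducible summand. As $f$ is finite, we
have $f_*\IC_Z=\bigoplus_\rho\rho\otimes P_\rho$. Here $P_\rho$ is the
intermediate extension of an irreducible local system on an open subset of
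$f(Z)$, hence a simple perverse sheaf. Let
$\Rad=Rq_*p^*[\dim\PP-1]$ be the Radon transform, where $p$ and $q$ are the
projections of the incidence variety to $\PP$ and $\PP^\vee$. By Brylinski's
theorem, ${}^p\mathcal H^0\circ\Rad$ induces an equivalence between the
categories of perverse sheaves on $\PP$ and on $\PP^\vee$, both taken modulo
constant sheaves; see \cite[\S5]{Brylinski} or
\cite[Ch.~IV]{Kiehl-Weissauer}. So ${}^p\mathcal H^0\Rad(P_\rho)$ has at most
one non-constant composition factor. For general $Y$ we have
$\IC_Z|_Y=\IC_Y[1]$, so the generic local system of this perverse sheaf is
$M_\rho$. The claim follows.

For very general $Y$, the subspace $\NS(\wt Y)_\CC$ is stable under monodromy.
Write
\[
\NS(\wt Y)_\CC\cap\IH^2(Y)=\bigoplus_\rho\rho\otimes N_\rho.
\]
Let $\rho$ be non-trivial on $G$, and suppose that the monodromy on $N_\rho$ is
non-trivial. By the claim, $M_\rho$ is the sum of $N_\rho$ and the monodromy
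invariants. So the $\rho$-isotypic part of $H^2(\wt Y,\CC)$ lies in the sum of
$\NS(\wt Y)_\CC$ and the image of $H^2(\wt Z,\CC)$. By (i), the group $G$ acts
trivially on the $(2,0)$-part of this sum. Hence $\rho$ does not occur in
$H^0(\wt Y,K_{\wt Y})$. But by (ii) there is a non-zero $\rho$-isotypic section
of $K_{\wt Z}+H$. It does not vanish identically on a general $\wt Y$, and
adjunction gives a contradiction.

So monodromy acts trivially on $N_\rho$ whenever $\rho$ is non-trivial on $G$.
Now take a class in $\NS(\wt Y)_\QQ$ and subtract its average over $G$. Up to
contracted curves, the result is a monodromy invariant rational Hodge class.
Since polarisable Hodge structures are semisimple, it lifts to a Hodge class on
$\wt Z$, that is, to $\NS(\wt Z)_\QQ$. Together with the surjectivity of
$\Pic^0(\wt Z)\to\Pic^0(\wt Y)$, this proves the lemma.
\end{proof}

To pass from very general complex points to points over $k$, we use the
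following result. Thin sets are meant in the sense of \cite[Ch.~3]{Serre}.

\begin{theorem}[{\cite[\S5]{Andre},
\cite[Thm.~1.1, Prop.~3.6 and \S8]{Maulik-Poonen}}]\label{thm:andre}
Consider a smooth projective family over a variety $S$. For $s\in S(k)$, the
specialisation map from the N\'eron--Severi group of the geometric generic
fibre to that of the fibre over $s$ is injective with torsion-free cokernel. It
is bijective for a Zariski dense set of $s\in S(k)$.

If $k=\ol\QQ$ and the family is defined over a number field $K$, with $S$ open
in an affine space over $K$, then it is bijective for all $s\in S(K)$ outside a
thin set.
\end{theorem}

\section{The factorial cover}\label{sec:covers}

We begin with a setting which contains all our constructions. Fix the following
data:
\begin{itemize}
\item a normal locally closed subvariety $X\subset\PP^N$ of dimension $n\geq2$,
not contained in $\{x_0=0\}$, with closure $\ol X$;
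\item a Galois cover $X_1\to X$ with group $\Gamma$;
\item a Galois cover $T\to\Aff^M=\Spec k[w_1,\dots,w_M]$ with group $G$, where
$M\geq1$ and $T$ is a rational variety.
\end{itemize}
Let $V_d$ be the space of forms of degree $d$ in $x_0,\dots,x_N$, and let $C_d$
be the total space of $\OO_X(d)^{\oplus M}$. Over $\{x_0\neq0\}$ we identify
$C_d$ with $X\times\Aff^M$ by means of $x_0^d$.

\begin{definition}
A cover $W\to C_d$ is \emph{admissible} if $k(W)$ is an intermediate field of
$k(X\times\Aff^M)\subset k(X_1\times T)$. Any $a\in V_d^M$ defines a section
$X\to C_d$, and we put $Y_a=W\times_{C_d}X$.
\end{definition}

Let $\PP$ be the projective space whose coordinates are the monomials of degree
$d$ in the $x_i$ and further variables $y_1,\dots,y_M$, where $w_j=y_j/x_0^d$.
Then $C_d$ is open in the cone $\ol C_d\subset\PP$ over the $d$-th Veronese
image of $\ol X$, with vertex $\PP^{M-1}$. Let $\ol W$ be the normalisation of
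$\ol C_d$ in $k(W)$. It is finite over $\PP$ and contains $W$ as an open
subset. The subspaces
\[
\Lambda_a=\{y_1=a_1(x),\ \dots,\ y_M=a_M(x)\}\subset\PP
\]
form a dense open subset of the Grassmannian of subspaces of codimension $M$.
We write $\ol Y_a$ for the preimage of $\Lambda_a$ in $\ol W$, so that
$Y_a=\ol Y_a\cap W$.

\begin{definition}
We call $a\in V_d^M$ \emph{good} if $\ol Y_a$ is a normal variety which meets
$\ol W_\reg$ in a big open subset, and both restrictions
$\Cl(\ol W)\to\Cl(\ol Y_a)$ and $\Cl(W)\to\Cl(Y_a)$ are bijective.
\end{definition}

\begin{proposition}\label{prop:lefschetz}
There is an integer $d_0$, depending only on the data fixed above, such that
the following holds for all $d\geq d_0$ and all admissible $W\to C_d$.
\begin{enumerate}
\item The good points are Zariski dense in $V_d^M$.
\item Let $M=1$ and $k=\ol\QQ$, and suppose that $X\subset\PP^N$ and $W\to C_d$
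are defined over a number field $K$. Then there is a non-empty set
$\mathcal A\subset V_d(K)$ of good points with the following property: if an
affine subspace $L\subset V_d$ over $K$ meets $\mathcal A$, then
$L(K)\setminus\mathcal A$ is thin in $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Most of the work concerns surfaces, so we reduce to this case first.

\step{Setup}
A divisorial component of $\ol W\setminus W$ has dimension $n+M-1$. Since
$n-1\geq1$, it cuts out a prime divisor on a general $\ol Y_a$. The other
components of $\ol W\setminus W$ meet $\ol Y_a$ in codimension at least two. So
the kernel of $\Cl(\ol W)\to\Cl(W)$ maps onto the kernel of
$\Cl(\ol Y_a)\to\Cl(Y_a)$. Therefore a general $a$ is good as soon as
$\Cl(\ol W)\to\Cl(\ol Y_a)$ is bijective.

We write $\Lambda_a$ as an intersection of $M$ hyperplanes, chosen one after
the other. If each is general with respect to the previous ones, then $a$ lies
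in any prescribed dense open set. The first $M-1$ hyperplanes cut out a normal
variety $Z\subset\ol W$ of dimension $n+1$, and $\Cl(\ol W)\cong\Cl(Z)$ by
Theorem~\ref{thm:RS}. If $n\geq3$, the same theorem applies to the last
hyperplane. This proves (1) with $d_0=1$, and in (2) we let $\mathcal A$ be the
set of $K$-points of a suitable dense open set. From now on let $n=2$.

\step{Step (A): Forms on $T$}
Let $\wt T$ be a $G$-equivariant resolution of the normalisation of $\PP^M$ in
$k(T)$, and let $H_T$ be the pullback of the hyperplane at infinity. We claim
that every non-trivial irreducible representation of $G$ occurs in
$H^0(\wt T,K_{\wt T}+MH_T)$.

Let $\wt T=T_M\supset\dots\supset T_1$ be the preimage of a general flag of
linear subspaces, with $\dim T_j=j$. For $j\geq2$ the restriction
\[
H^0(T_j,K_{T_j}+jH_T)\to H^0(T_{j-1},K_{T_{j-1}}+(j-1)H_T)
\]
is surjective by Kawamata--Viehweg vanishing. So it suffices to treat the
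connected Galois cover $\tau\colon T_1\to\PP^1$. The isotypic summand of
$\tau_*\OO_{T_1}$ for a non-trivial representation is a non-zero vector bundle
without sections. It is thus a sum of line bundles of negative degree, and its
twist by $\OO(-1)$ has non-zero $H^1$. The claim follows by Serre duality.

\step{Step (B): Forms on the largest admissible cover}
Let $\ol X_1$ be the normalisation of $\ol X$ in $k(X_1)$. Let $\wt X_1$ be a
$\Gamma$-equivariant resolution, and $H_X$ the pullback of $\{x_0=0\}$ to it.
Every irreducible representation of $\Gamma$ occurs in the generic fibre of the
direct image of $\OO(K_{\wt X_1})$ on $\ol X$. So there is a $c>0$ such that
all of them occur in $H^0(\wt X_1,K_{\wt X_1}+cH_X)$. Choose a rational number
$0<\delta<1$ such that $(\wt T,\delta H_T)$ is klt, and an integer
$d_0\geq c/\delta$. Let $d\geq d_0$.

Let $\ol W_1$ be the normalisation of $\ol C_d$ in $k(X_1\times T)$, with its
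action of $\Pi=\Gamma\times G$. Choose an equivariant resolution $\wt W_1$ with
a birational morphism $\beta\colon\wt W_1\to\wt X_1\times\wt T$. We keep the
names $H_X$ and $H_T$ for the pullbacks to $\wt W_1$, and let $H$ be the
pullback of the hyperplane $\{x_0^d=0\}\subset\PP$. The map to $\PP$ is given
by the $w_j$ and the monomials of degree at most $d$ in the $x_i/x_0$. Hence,
coefficient by coefficient,
\[
H=\max(dH_X,H_T),\qquad\text{and so}\qquad MH\geq\delta dH_X+(M-\delta)H_T.
\]
Take $\omega\in H^0(K_{\wt X_1}+cH_X)$ and $\theta\in H^0(K_{\wt T}+MH_T)$,
both non-zero and viewed as rational forms of top degree. If $K_\beta$ is the
relative canonical divisor of $\beta$, then on $\wt W_1$ we get
\[
\ddiv(\omega\wedge\theta)+MH\ \geq\ K_\beta+(\delta d-c)H_X-\delta H_T
\ \geq\ K_\beta-\delta H_T.
\]
All coefficients on the right exceed $-1$, because
$(\wt X_1\times\wt T,\delta H_T)$ is klt. The left side has integer
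coefficients, so it is effective. By Step~(A), every irreducible representation
of $\Pi$ which is non-trivial on $G$ therefore occurs in
$H^0(\wt W_1,K_{\wt W_1}+MH)$. Moreover $G$ acts trivially on
$H^2(\wt W_1,\OO)$, since this space equals $H^2(\wt X_1,\OO)$ by the
rationality of $T$.

Let $Z_1\subset\ol W_1$ and $\wt Z_1\subset\wt W_1$ be the threefolds cut out
by the first $M-1$ hyperplanes. As these hyperplanes are general, $Z_1$ is a
normal variety which is generically Galois over its image in $\PP$ with group
$\Pi$, and $\wt Z_1$ is a resolution. It satisfies condition (i) of
Lemma~\ref{lem:NL} by \eqref{eq:KV}, and condition (ii) by adjunction. Since
$W$ is admissible, $Z=Z_1/\Delta$ for a subgroup $\Delta\subset\Pi$.

\step{Step (C): Very general sections}
All these objects are defined over a countable algebraically closed subfield
$k_0\subset k$. We embed $k_0$ into $\CC$ and work over $\CC$ in this step. Let
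$Y_1\subset Z_1$ be a very general hyperplane section and
$Y=Y_1/\Delta\subset Z$.

The image of $Z_1$ in $\PP$ is a cone over $\ol X$ whose vertex is a point.
Outside the finite preimage of the vertex, projection defines a morphism from
$Z_1$ to $\ol X_1$ with one-dimensional fibres. It induces
$Y_1/G\cong\ol X_1$. So the classes in $\Cl(Y_1)_\QQ^G$ are pulled back from
$\ol X_1$, and in particular they extend to $Z_1$. By Lemma~\ref{lem:NL}, the
map $\Cl(Z_1)_\QQ\to\Cl(Y_1)_\QQ$ is surjective. Taking $\Delta$-invariants, we
see that $\Cl(Z)\to\Cl(Y)$ has torsion cokernel. This cokernel vanishes by
Lemma~\ref{lem:torsionfree}.

\step{Step (D): Specialisation}
Fix a resolution $\wt Z\to Z$. Let $S\subset\PP^\vee$ be a dense open set of
hyperplanes $h$ which are general in all the senses used above, and such that
the preimages $\wt Y_h\subset\wt Z$ of the sections $Y_h\subset Z$ form a
smooth family. By Theorem~\ref{thm:RS} we may assume that $\Cl(Z)\to\Cl(Y_h)$
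is injective for all $h\in S(k)$. Since $\Pic^0(\wt Z)\to\Pic^0(\wt Y_h)$ is
surjective, the map $\Cl(Z)\to\Cl(Y_h)$ is surjective if and only if
\begin{equation}\label{eq:gen}
\NS(\wt Y_h)\text{ is generated by }\NS(\wt Z)\text{ and curves of
$H$-degree zero.}
\end{equation}
This condition is unaffected by extensions of algebraically closed fields. By
Step~(C), it holds for some complex hyperplane which is generic over $k_0$. So
it holds for the geometric generic fibre of the family. A curve of degree zero
specialises to a sum of such curves. Hence \eqref{eq:gen} holds for every
$h\in S(k)$ at which the specialisation map is bijective, and (1) follows from
Theorem~\ref{thm:andre}.

In the situation of (2) we have $Z=\ol W$, and we may take $\wt Z$ and
$S\subset V_d$ to be defined over $K$. Let $\mathcal A\subset S(K)$ be the set
of points where specialisation is bijective. It is non-empty by
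Theorem~\ref{thm:andre} and Hilbert's irreducibility theorem. Suppose that $L$
meets $\mathcal A$. Picard numbers cannot drop under specialisation, so the
geometric generic fibres over $L\cap S$ and over $S$ have the same Picard
number. Now apply Theorem~\ref{thm:andre} to the family over $L\cap S$.
\end{proof}

Our first choice for $T$ is the affine line with the action of $\mu_m$.

\begin{lemma}\label{lem:root}
Let $X$ be a normal quasi-projective variety of dimension at least two and
$X'\to X$ a Galois cover. Let $D$ be a $\QQ$-Cartier divisor on $X$ and
$x\in X$ a closed point. There are $m\geq2$ and $h\in k(X)^*$ such that the
normalisation $Y$ of $X'$ in $k(X')(\sqrt[m]{h})$ has the following properties:
\begin{enumerate}
\item the pullback $\Cl(X')\to\Cl(Y)$ is bijective;
\item the pullback of $D$ to $Y$ is Cartier at all points over $x$;
\item if $X'$ is klt, then so is $Y$.
\end{enumerate}
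\end{lemma}

\begin{proof}
Choose $m\geq2$ with $mD$ Cartier. After adding a Cartier divisor to $D$, we
may assume that $\OO(mD)=\OO_X(1)$ for an embedding $X\subset\PP^N$, and that
$\ddiv(x_0)=mD+\ddiv(g)$ with $g\in k(X)^*$. Let $X_1$ be the normalisation of
$X$ in $k(X')(\sqrt[m]{g})$, and let $T\to\Aff^1$ be given by $t^m=w$.

Take $d\geq d_0$ with $d\equiv1\pmod m$. Let $W$ be the normalisation of $C_d$
in the field
\[
k(X')(z),\qquad z^m=g^dw.
\]
It is admissible, as we can take $z=(\sqrt[m]{g})^d\,t$. Over an open set
$U\subset X$ on which $D=\ddiv(\varphi)$, the function
$(\varphi^dz)^m=(\varphi^mg)^dw$ is a fibre coordinate of $C_d$. So
$W|_U=X'|_U\times\Aff^1$ with coordinate $\varphi^dz$. Thus, over a big open
subset of $X$, the variety $W$ is the total space of a line bundle on $X'$.
This gives $\Cl(X')\cong\Cl(W)$.

By Proposition~\ref{prop:lefschetz} there is a good $a\in V_d$ whose divisor
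$B\subset X$ is general; in particular $x\notin B$. Put $Y=Y_a$ and
$h=g^da/x_0^d$. Then (1) holds, and
\[
\ddiv(h)=B-dmD.
\]
Over $X\setminus B$, the pullback of $dD$ is the divisor of $z^{-1}$. Since
$mD$ is Cartier and $d\equiv1\pmod m$, we get (2).

In codimension one, $Y\to X'$ is ramified exactly over the pullback $B'$ of
$B$, with index $m$. The divisor $B'$ is a general member of a base point free
linear system. So if $X'$ is klt, then $(X',(1-\frac1m)B')$ is klt, and hence
$Y$ is klt, by \cite[Lem.~5.17 and Prop.~5.20]{Kollar-Mori}.
\end{proof}

\begin{theorem}\label{thm:local}
Let $X$ be a $\QQ$-factorial variety. There is a Galois cover $Y\to X$ with
abelian group such that $Y$ is locally factorial and $\Cl(X)\to\Cl(Y)$ is
bijective. If $X$ is quasi-projective and klt, then $Y$ can be chosen klt.
\end{theorem}

\begin{proof}
We may assume $\dim X\geq2$. By Lemma~\ref{lem:finite}, finitely many divisors
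$D_1,\dots,D_r$ generate $\Cl(X)/\Pic(X)$. Consider the abelian covers
$X'\to X$ for which $\Cl(X)\to\Cl(X')$ is bijective; the identity is one of
them. Let $N(X')\subset X$ be the image of the closed set where the pullback of
some $D_i$ is not Cartier. Choose $X'$ with $N(X')$ minimal.

Suppose that $N(X')$ contains a closed point $x$. By Lemma~\ref{lem:chow}, this
point has a big quasi-projective neighbourhood $X^\circ$. Starting with
$X'|_{X^\circ}\to X^\circ$, apply Lemma~\ref{lem:root} to $D_1,\dots,D_r$ in
turn. Each step adjoins a root of an element of $k(X)$, so all the covers are
abelian over $X^\circ$. Let $X''$ be the normalisation of $X$ in the resulting
field. As $X^\circ$ is big, $\Cl(X)\to\Cl(X'')$ is bijective. Pullbacks of
Cartier divisors are Cartier, so $N(X'')\subset N(X')\setminus\{x\}$. This
contradicts minimality.

Hence $N(X')$ is empty. Then $\Cl(X')$ is generated by Cartier divisors, and
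$Y=X'$ is locally factorial. If $X$ is quasi-projective and klt, we take
$X^\circ=X$ and run the same argument among klt covers.
\end{proof}

\begin{corollary}\label{cor:klt}
\leavevmode
\begin{enumerate}
\item Every $\QQ$-factorial quasi-projective klt variety is the quotient of a
locally factorial variety with canonical singularities by a finite abelian
group.
\item Every $\QQ$-factorial projective Mori dream space is the quotient of a
locally factorial one, with the same class group, by a finite abelian group.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\pi\colon Y\to X$ be as in Theorem~\ref{thm:local}. For (1), note that a
klt variety with Cartier canonical divisor is canonical. For (2), choose a
finitely generated group $\Lambda$ of divisors on $X$ which maps onto
$\Cl(X)\cong\Cl(Y)$. The ring $A=\bigoplus_{E\in\Lambda}H^0(X,\OO(E))$ is a
finitely generated domain. The ring
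$\bigoplus_{E\in\Lambda}H^0(Y,\OO(\pi^*E))$ is a domain on which the Galois
group acts with invariants $A$. So it lies in the integral closure of $A$ in a
finite field extension, and is a finite $A$-module. The Cox ring of $Y$ is a
quotient of it.
\end{proof}

To make divisors principal, we take for $T$ a torus with the action of a
monomial group.

\begin{theorem}\label{thm:affine}
Let $X$ be a normal affine variety of dimension at least two, and let
$A\subset\Cl(X)$ be a finite subgroup. There is a Galois cover $Y\to X$ such
that pullback induces an isomorphism $\Cl(X)/A\cong\Cl(Y)$.
\end{theorem}

\begin{proof}
Choose divisors $D_1,\dots,D_r$ which generate $A$, with $r\geq1$, and an
integer $m\geq2$ such that $mD_i=\ddiv(g_i)$ for all $i$. Let $X_1$ be the
normalisation of $X$ in $k(X)(\sqrt[m]{g_1},\dots,\sqrt[m]{g_r})$. Embed $X$
into $\{x_0\neq0\}\subset\PP^N$, so that $C_d=X\times\Aff^M$ for all $d$, where
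$M=r(m-1)$. Consider the torus
\[
T=\Big\{(t_{ij})\in\Gm^{r\times m}\ \Big|\ \prod_{j=1}^mt_{ij}=1
\text{ for all }i\Big\}.
\]
Let $G=T[m]\rtimes(S_m)^r$, where the $m$-torsion subgroup acts by translations
and the $i$-th symmetric group permutes $t_{i1},\dots,t_{im}$. Put
$u_{ij}=t_{ij}^m$. Then $T/G=\Aff^M$, with coordinates the elementary symmetric
functions
\[
w_{il}=e_l(u_{i1},\dots,u_{im}),\qquad1\leq l\leq m-1.
\]

Put $z_{ij}=\sqrt[m]{g_i}\;t_{ij}$, and let $W$ be the normalisation of
$X\times\Aff^M$ in $k(X)(z_{ij})$. This is an admissible cover. The field
$k(X)(z_{ij})$ is stable under $G$. Its $T[m]$-invariants are $k(X)(u_{ij})$,
because $u_{ij}=z_{ij}^m/g_i$ and $\prod_jz_{ij}=g_i$. Hence
$W/G=X\times\Aff^M$.

Let $U\subset X$ be an affine open set on which $D_i=\ddiv(\varphi_i)$ for all
$i$. Then $(z_{ij}/\varphi_i)^m$ and $u_{ij}$ differ by a unit on $U$. So the
Laurent polynomial ring
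\[
\OO(U)\big[(z_{ij}/\varphi_i)^{\pm1}\ \big|\ 1\leq i\leq r,\ 1\leq j\leq m-1\big]
\]
is finite over $\OO(U)[w_{il}]$. Being normal, it is the coordinate ring of
$W|_U$. Thus over $X_\reg$, the variety $W$ is the torus torsor of the line
bundles $\OO(D_i)$, each taken $m-1$ times. The preimage of $X_\reg$ is big in
$W$, so $\Cl(W)=\Cl(X)/A$.

By Proposition~\ref{prop:lefschetz}, there is a good $a$ for large $d$. Then
$Y=Y_a$ is a normal variety with $\Cl(Y)=\Cl(X)/A$. The group $G$ acts on $Y$,
and $Y/G=X$, since in characteristic $0$ taking invariants commutes with base
change.
\end{proof}

\begin{proof}[Proof of parts (1) and (2) of the Main Theorem]
The conditions are necessary by the norm argument recalled in
Section~\ref{sec:prelim}. Sufficiency in (1) is Theorem~\ref{thm:local}. In
(2), the group $\Cl(R)$ is finite by Lemma~\ref{lem:finite}. If $\dim R\geq2$,
apply Theorem~\ref{thm:affine} with $A=\Cl(R)$. A smooth affine curve with
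finite class group is rational, so its coordinate ring is already factorial.
\end{proof}

\begin{remark}
The analytic analogue of these results is false. A rational surface singularity
has finite analytic class group. But by Egbert Brieskorn's results
\cite{Brieskorn}, a factorial two-dimensional analytic germ is smooth or of
type $E_8$, and so every normal germ that it covers is a quotient singularity.
If $X$ has a rational surface singularity which is not a quotient singularity,
then Theorem~\ref{thm:local} must therefore produce factorial local rings which
are not analytically factorial, as in Example~\ref{ex:quadric}.
\end{remark}

\begin{remark}
Some condition on the ground field is needed. Let $X$ be the affine cone over a
smooth plane cubic over $\ol\FF_p$. Its class group, which equals that of the
local ring at the vertex, is torsion of unbounded exponent. A locally factorial
cover of degree $e$ would force this group to be killed by $e$.
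\end{remark}

\section{An application to finitely generated rings}\label{sec:arith}

Over $\ZZ$, a cover can also acquire new divisor classes because a fibre
becomes reducible. We give up the Galois property and treat one class of prime
order at a time. The equation is then simple enough to keep all fibre
components prime.

We use the following form of Hilbert's irreducibility theorem. For a number
field $K$, the integral points of a thin subset of $K^s$ have density zero
\cite[Thm.~3.4.4]{Serre}. So a thin set can be avoided by a point of $\OO_K^s$
with prescribed residues modulo finitely many primes.

\begin{theorem}\label{thm:arith}
Let $R\supset\ZZ$ be a normal domain of finite type over $\ZZ$ with
$\dim R\geq3$, and let $[D]\in\Cl(R)$ have prime order $\ell$. There is a
normal domain $R'\supset R$, finite of degree $2\ell$ over $R$, such that
$\Cl(R)\to\Cl(R')$ is surjective and sends $[D]$ to zero.
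\end{theorem}

\begin{proof}
We choose the extension within an explicit family.

\step{Setup}
Let $K$ be the algebraic closure of $\QQ$ in $\Frac(R)$. It is a number field,
and $\OO_K\subset R$. Embed $X=\Spec R$ into $\Aff^N_{\OO_K}$. The generic
fibre $X_K$ is geometrically integral and normal of dimension $n\geq2$. We
identify $V_d$ with the polynomials of degree at most $d$ on $\Aff^N$. Write
$\ell D=\ddiv(g)$, and for $a\in R$ put
\[
P_a(z)=z^{2\ell}-agz^\ell+g^2.
\]
With $u=z^\ell/g$, the equation $P_a=0$ reads $u+u^{-1}=a$.

Let $W$ be the normalisation of $X_K\times\Aff^1$ in $\Frac(R)(z)$, where
$w=u+u^{-1}$. As in the proof of Theorem~\ref{thm:affine}, it is the
$\Gm$-torsor of $\OO(D)$ over the smooth locus of $X_K$. So it is geometrically
integral, and $\Cl(X_K)\to\Cl(W)$ is surjective. Over $\ol K$ it is admissible,
if $X_1$ is obtained by adjoining $\sqrt[\ell]{g}$ and $T=\Gm\to\Aff^1$ is the
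dihedral cover $w=t^\ell+t^{-\ell}$.

Let $\pp$ be a maximal ideal of $\OO_K$ and $F$ an irreducible component of the
fibre $X_\pp$, with its reduced structure. This is a prime divisor on $X$.
Choose an equation $\varphi$ for $D$ at its generic point, so that
$g_F=g/\varphi^\ell$ is a unit there. We call $a$ \emph{inert at $\pp$} if for
every such $F$ the polynomial
\[
z^{2\ell}-ag_Fz^\ell+g_F^2
\]
is irreducible over the function field $\kappa(F)$. In this case, adjoining a
root of it to $\OO_{X,F}$ gives a discrete valuation ring with the same
uniformiser. So the pullback of $F$ to the normalisation of $X$ in
$\Frac(R)[z]/(P_a)$ is a prime divisor.

Let $X^*\subset X$ be the open set where $X$ is smooth over $\OO_K$ and $g$ is
a unit. For almost all $\pp$, the fibre $X_\pp$ is integral and meets $X^*$.
Geometric integrality spreads out from the generic fibre. Hence, if the
hypersurface $\{P_a=0\}\subset X^*_K\times\Aff^1$ is geometrically integral,
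then $a$ is inert at almost all $\pp$. By Bertini this applies to a general
$a\in V_d(\OO_K)$, for any $d\geq1$.

\step{Step (A): One prime at a time}
We show that for every $\pp$ some $b_\pp\in R$ is inert at $\pp$. Let $p$ be
the residue characteristic. On each component $F$ of $X_\pp$ choose two
distinct smooth closed points $\xi_1,\xi_2$ which lie on no other component and
at which $g_F|_F$ is a unit. By the Lang--Weil estimates we may assume that
$q=\#\kappa(\xi_2)$ is at least $7$, and that $q\equiv1\pmod\ell$ if
$\ell\neq p$. By the Chinese remainder theorem, we can prescribe the values and
differentials of $b_\pp|_F$ at all these points simultaneously.

The quadratic extension of $\kappa(\xi_1)$ contains an element of norm one
outside $\kappa(\xi_1)$. Let $b_\pp(\xi_1)$ be its trace. Then $u^2-b_\pp u+1$
is irreducible over $\kappa(\xi_1)$, and hence over $\kappa(F)$.

Let $b_\pp(\xi_2)=u_0+u_0^{-1}$ with
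$u_0\in\kappa(\xi_2)^*\setminus\{\pm1\}$. The double cover $u^2-b_\pp u+1=0$ of
$F$ is \'etale, and thus smooth, at $(\xi_2,u_0)$. If $\ell\neq p$, choose
$u_0$ such that $g_F(\xi_2)u_0$ is not an $\ell$-th power. This is possible
because $(q-1)(1-1/\ell)>2$. If $\ell=p$, choose the differential
$db_\pp=(1-u^{-2})\,du$ at $\xi_2$ such that $d(g_Fu)\neq0$ at $(\xi_2,u_0)$.

In both cases $g_Fu$ is not an $\ell$-th power in the regular local ring at
$(\xi_2,u_0)$, and so not in its fraction field $\kappa(F)(u)$. As $\ell$ is
prime, a root of $z^\ell=g_Fu$ has degree $2\ell$ over $\kappa(F)$. Therefore
$b_\pp$ is inert at $\pp$.

A single general element of $V_1(\OO_K)$ can serve as $b_\pp$ for almost all
$\pp$. So we can fix $d\geq d_0$ such that all the $b_\pp$ come from
$V_d(\OO_K)$. Let $\mathcal A\subset V_d(K)$ be as in
Proposition~\ref{prop:lefschetz}.

\step{Step (B): Pencils}
We claim that for a general pair $(a_0,a_1)\in V_d(\OO_K)^2$ there is a finite
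set $\Sigma$ of primes such that every member
\[
a_s=a_0+s(a_1-a_0),\qquad s\in\OO_K,
\]
is inert at all $\pp\notin\Sigma$.

Let $E=\{a_0=a_1\}\subset X^*$ and $E'=\{P_{a_0}=0\}\subset E\times\Aff^1$. The
generic fibre of $E'$ is the intersection of two general hyperplane sections of
$W$ over $X_K^*$. It has dimension $n-1\geq1$, so it is geometrically integral,
and the same holds for $E_K$. Hence $E_\pp$ and $E'_\pp$ are integral for
almost all $\pp$. For such $\pp$, the polynomial $P_{a_0}$ is irreducible over
the residue field at the generic point $\zeta$ of $E_\pp$. The monic polynomial
$P_{a_s}$ has coefficients in the regular local ring of $X_\pp$ at $\zeta$, and
it reduces to $P_{a_0}$. So it is irreducible over the function field of
$X_\pp$, as claimed.

\step{Step (C): All primes at once}
Choose a general $a_0\in V_d(\OO_K)$, and let $\Sigma_0$ be the finite set of
primes at which it is not inert. Since $V_d(K)\setminus\mathcal A$ is thin, we
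find $a_1\in\mathcal A\cap V_d(\OO_K)$ such that $(a_0,a_1)$ is general and
$a_1\equiv b_\pp\pmod\pp$ for all $\pp\in\Sigma_0$. Let
$\Sigma\supset\Sigma_0$ be as in Step~(B). The line through $a_0$ and $a_1$
meets $\mathcal A$. So there is an $s\in\OO_K$ with $a_s\in\mathcal A$ and
\[
s\equiv1\pmod\pp\quad\text{for }\pp\in\Sigma_0,\qquad
s\equiv0\pmod\pp\quad\text{for }\pp\in\Sigma\setminus\Sigma_0.
\]
Being inert at $\pp$ depends only on the residue modulo $\pp$. Hence $a=a_s$ is
good and inert at every prime.

\step{Conclusion}
Let $\pi\colon Y=\Spec R'\to X$ be the normalisation of $X$ in the field
$\Frac(R)[z]/(P_a)$. It is finite of degree $2\ell$, and $Y_K=Y_a$. The
elements $u^{\pm1}$ are integral over $R$, so $u=z^\ell/g$ is a unit of $R'$.
Therefore $\pi^*D=\ddiv(z)$.

As $a$ is good, $\Cl(\ol W)\to\Cl(\ol Y_a)$ is bijective over $\ol K$. To
descend this to $K$, let $U$ be either $\ol W_\reg$ or the smooth locus of
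$\ol Y_a\cap\ol W_\reg$. In both cases $U$ is big in a geometrically integral
normal projective variety, so all units on $U_{\ol K}$ are constant. The
Hochschild--Serre spectral sequence gives exact sequences
\[
0\to\Pic(U)\to\Pic(U_{\ol K})^{\Gal(\ol K/K)}\to\Br(K),
\]
compatible with restriction. So $\Cl(\ol W)\to\Cl(\ol Y_a)$ is bijective over
$K$ as well. It follows that all the maps in
\[
\Cl(X)\to\Cl(X_K)\to\Cl(W)\to\Cl(Y_K)
\]
are surjective. The kernel of $\Cl(Y)\to\Cl(Y_K)$ is generated by the
components of the fibres $Y_\pp$. Each of these is the pullback of a component
of $X_\pp$, because $a$ is inert at $\pp$. Hence $\Cl(X)\to\Cl(Y)$ is
surjective.
\end{proof}

\begin{proof}[Proof of part (3) of the Main Theorem]
Necessity follows by taking norms. The class group of a normal domain of finite
type over $\ZZ$ is finitely generated, by a theorem of Peter Roquette
\cite[Ch.~2, \S7]{Lang}. So if it is torsion, then it is finite.
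Theorem~\ref{thm:arith} decreases its order, and $R'$ satisfies the same
assumptions as $R$. We conclude by induction.
\end{proof}

\begin{remark}
The assumption $\dim R\geq3$ enters through Proposition~\ref{prop:lefschetz}
and through Step~(B). If $\dim R=2$, then the generic fibre is a curve over a
number field, and one would have to control the Mordell--Weil group of the
Jacobian of its cover. We do not know whether part (3) of the Main Theorem
holds in this case.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des
motifs}, Publ. Math. IH\'ES 83 (1996), 5--49.

\bibitem{Braun-Moraga} L.~Braun, J.~Moraga, \emph{Reductive covers of klt
varieties}, arXiv:2210.10095.

\bibitem{Brieskorn} E.~Brieskorn, \emph{Rationale Singularit\"aten komplexer
Fl\"achen}, Invent. Math. 4 (1968), 336--358.

\bibitem{Brylinski} J.-L.~Brylinski, \emph{Transformations canoniques,
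dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et
sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986), 3--134.

\bibitem{Buium} A.~Buium, \emph{Sur le nombre de Picard des rev\^etements
doubles des surfaces alg\'ebriques}, C. R. Acad. Sci. Paris 296 (1983),
361--364.

\bibitem{EKW} E.~J.~Elizondo, K.~Kurano, K.~Watanabe, \emph{The total
coordinate ring of a normal projective variety}, J. Algebra 276 (2004),
625--637.

\bibitem{Frey-Jarden} G.~Frey, M.~Jarden, \emph{Approximation theory and the
rank of abelian varieties over large algebraic fields}, Proc. London Math. Soc.
28 (1974), 112--128.

\bibitem{Geraschenko-Satriano} A.~Geraschenko, M.~Satriano, \emph{Torus
quotients as global quotients by finite groups}, J. London Math. Soc. 92
(2015), 736--759.

\bibitem{Golod} E.~S.~Golod, I.~R.~Shafarevich, \emph{On the class field
tower}, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 261--272.

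\bibitem{Goresky-MacPherson} M.~Goresky, R.~MacPherson, \emph{Stratified Morse
theory}, Springer, 1988.

\bibitem{Ji} L.~Ji, \emph{The Noether--Lefschetz theorem in arbitrary
characteristic}, arXiv:2107.12962.

\bibitem{Jouanolou} J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et
applications}, Birkh\"auser, 1983.

\bibitem{Kawamata} Y.~Kawamata, \emph{Characterization of abelian varieties},
Compositio Math. 43 (1981), 253--276.

\bibitem{Kiehl-Weissauer} R.~Kiehl, R.~Weissauer, \emph{Weil conjectures,
perverse sheaves and $\ell$-adic Fourier transform}, Springer, 2001.

\bibitem{Kollar-Mori} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of
algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Kresch-Vistoli} A.~Kresch, A.~Vistoli, \emph{On coverings of
Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math.
Soc. 36 (2004), 188--192.

\bibitem{Lang} S.~Lang, \emph{Fundamentals of Diophantine geometry}, Springer,
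1983.

\bibitem{Maulik-Poonen} D.~Maulik, B.~Poonen, \emph{N\'eron--Severi groups
under specialization}, Duke Math. J. 161 (2012), 2167--2206.

\bibitem{RS06} G.~V.~Ravindra, V.~Srinivas, \emph{The Grothendieck--Lefschetz
theorem for normal projective varieties}, J. Algebraic Geom. 15 (2006),
563--590.

\bibitem{RS09} G.~V.~Ravindra, V.~Srinivas, \emph{The Noether--Lefschetz
theorem for the divisor class group}, J. Algebra 322 (2009), 3373--3391.

\bibitem{Raynaud-Gruson} M.~Raynaud, L.~Gruson, \emph{Crit\`eres de platitude
et de projectivit\'e}, Invent. Math. 13 (1971), 1--89.

\bibitem{Serre} J.-P.~Serre, \emph{Topics in Galois theory}, Jones and
Bartlett, 1992.

\bibitem{Storch} U.~Storch, \emph{Fastfaktorielle Ringe}, Schriftenreihe Math.
Inst. Univ. M\"unster 36, 1967.

\end{thebibliography}

\end{document}
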